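# ODE/IM correspondence on the lattice: the scaling limit of the XXZ spin chain and the spectral determinants of the monster potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the twisted XXZ spin chain of length $L$ in the critical regime $-1<\Delta<1$, and all of its states with energy within $O(1/L)$ of the ground state. Outside one explicit sequence of anisotropies, we prove that the transfer matrix eigenvalue of each state converges, at both edges of the distribution of Bethe roots, to the Stokes multiplier of a monster potential of Bazhanov, Lukyanov and Zamolodchikov. For generic anisotropy and twist, the rescaled Bethe roots converge to the spectrum of that potential. In each spin sector the states are labelled by an integer and two partitions, and each partition selects one potential. No hypothesis is made on the location of the Bethe roots.

## 1 Introduction

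This paper is about the way in which the Schrödinger equation

$$\frac{d^2\psi}{dx^2}=(V-E)\psi,\qquad V(x)=x^{2\alpha}+\frac{\ell(\ell+1)}{x^2}-2\frac{d^2}{dx^2}\log P(x^{2\alpha+2})\tag{1.1}$$

arises from a spin chain. Here $\alpha>0$, the variable $x$ lies on the universal cover of $\mathbb C^*$, and $P$ is a monic polynomial. We call $V$ a *monster potential* if, for every $E$, all solutions are meromorphic on the cover. The case $P=1$ is the ground state potential studied in [Deg24]. We put

$$g=\frac1{\alpha+1},\quad \varepsilon=1-g,\quad q=e^{i\pi g},\quad 2p=g\left(\ell+\tfrac12\right),\quad B=\int_0^1\sqrt{1-x^{2\alpha}}\,dx .$$

We call $\alpha$ *resonant* if $1/\alpha$ is an odd integer. For non-resonant $\alpha$, *Sibuya's solution* is fixed by

$$\psi(x,E)\sim x^{-\alpha/2}\exp\Big(-\sum_{j\ge0}\binom{1/2}{j}\frac{(-E)^jx^{\alpha+1-2\alpha j}}{\alpha+1-2\alpha j}\Big),\qquad x\to+\infty .$$

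With $\psi_k=q^{-k/2}\psi(q^kx,q^{-2k}E)$, the *Stokes multiplier* is defined by $\psi_1+\psi_{-1}=\mathcal T(E)\psi_0$. It is entire in $E$, in $\ell$ and in the coefficients of $P$.

Suppose that $P(0)\ne0$ and $-2p\notin\mathbb Z_{\ge0}+g\mathbb Z_{\ge0}$. Then there is a *Frobenius solution* $\chi=x^{\ell+1}F(x^{2\alpha+2},Ex^2)$, with $F$ analytic and $F(0,0)=1$. The *spectral determinant* is the Wronskian $\mathcal Q(E)=\mathcal W[\psi,\chi]$.

We now introduce the spin chain. Let $L$ be even, $\varphi\in\mathbb R$, $\gamma=\pi\varepsilon$, and

$$\operatorname{sh}w=\frac{\sinh\varepsilon w}{\sin\gamma},\qquad a(w)=i\operatorname{sh}\left(w-\tfrac{i\pi}2\right),\qquad b(w)=a(-w),$$

$$R(w)=a\,\frac{1+\sigma^z\otimes\sigma^z}2+b\,\frac{1-\sigma^z\otimes\sigma^z}2+\sigma^+\otimes\sigma^-+\sigma^-\otimes\sigma^+ .$$

The normalized transfer matrices of the six-vertex model are the commuting operators

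$$\mathbf t(w)=\Lambda(w)^{-L}\operatorname{tr}_0\left[R_{0L}e^{i\pi\varphi\sigma_0^z/L}\cdots R_{01}e^{i\pi\varphi\sigma_0^z/L}\right],\qquad \log\Lambda(w)=\int_{\mathbb R}\frac{\log|\operatorname{sh}(y+i\pi)|}{\pi\cosh(w-y)}\,dy .$$

The function $\Lambda$ is continued analytically from $|\operatorname{Im}w|<\pi/2$. This family contains the XXZ Hamiltonian with $\Delta=\cos\gamma$,

$$H=\sum_{j\in\mathbb Z/L}\Big[\Delta S^z_jS^z_{j+1}-\tfrac12\big(e^{-2\pi i\varphi/L}S_j^+S_{j+1}^-+e^{2\pi i\varphi/L}S_j^-S_{j+1}^+\big)\Big].$$

Indeed, with $e_\infty$ the bulk energy per site,

$$\mathbf e:=\frac L{2\pi i}\,(\mathbf t^{-1}\mathbf t')\left(-\tfrac{i\pi}2\right)=\frac{\varepsilon L}{\pi\sin\gamma}\,(H-Le_\infty).$$

We work in a sector $S^z=n\ge0$; negative $n$ follows by spin reversal. A *state* is a joint eigenvalue $t(w)$ of the $\mathbf t(w)$, counted with multiplicity. Its *energy* $\mathsf e$ is the corresponding eigenvalue of $\mathbf e$.

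The parameters are *generic* if $1,\varepsilon,\varphi$ are linearly independent over $\mathbb Q$. In that case each state has a unique *Baxter function* $Q(w)=\prod_{j=1}^M\operatorname{sh}(w-w_j)$, with $M=L/2-n$, such that

$$(-1)^M\Lambda^L\,t(w)Q(w)=e^{i\pi\varphi}a^LQ(w+i\pi)+e^{-i\pi\varphi}b^LQ(w-i\pi).\tag{1.2}$$

The $w_j$ are the *Bethe roots*.

In Section 5 we attach to each partition $\nu$ and each real $\ell$ a monster potential with $\deg P=|\nu|$, algebraic in $\ell$. Let $\mathcal T_\nu(E;\ell)$ and $\mathcal Q_\nu(E;\ell)$ be its Stokes multiplier and spectral determinant. A *label* is a triple $(m,\nu_+,\nu_-)$ made of an integer and two partitions. Its angular momenta and its energy are

$$\ell_\pm=n-\tfrac12\pm(\alpha+1)(m+\varphi),\qquad \frac{gn^2}2+\frac{(m+\varphi)^2}{2g}-\frac1{12}+|\nu_+|+|\nu_-| .$$

We prove two theorems.

**Theorem 1.1.** *Let $\alpha>0$ be non-resonant, let $n\ge0$ and $\varphi\in\mathbb R$, and let $X$ be a real number that is not the energy of a label. For all large even $L$, the states with $\mathsf e<X$ can be put in bijection with the labels of energy less than $X$, so that the following holds for each label as $L\to\infty$. The energy of the state tends to that of the label, and for both signs*

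$$t\big(\pm(\log L+w)\big)\longrightarrow(-1)^m\exp\Big(-2\tan\frac\pi{2\alpha}\;e^{-w}\Big)\,\mathcal T_{\nu_\pm}(E;\ell_\pm),\qquad E=\Big(\frac{e^{-w}}B\Big)^{2\varepsilon},$$

*locally uniformly in $w\in\mathbb C$.*

Section 6.3 contains the proof.

**Theorem 1.2.** *Suppose moreover that the parameters are generic, and put $E_j^\pm=(Le^{\mp w_j}/B)^{2\varepsilon}$. For the state with label $(m,\nu_+,\nu_-)$:*

*i) the numbers $E_j^\pm$ converge on compact sets, with multiplicities, to the zeros of $\mathcal Q_{\nu_\pm}(E;\ell_\pm)$;*

*ii) if $\alpha>1$, then, locally uniformly in $E$,*

$$\prod_{j=1}^M\Big(1-\frac E{E_j^\pm}\Big)\longrightarrow\frac{\mathcal Q_{\nu_\pm}(E;\ell_\pm)}{\mathcal Q_{\nu_\pm}(0;\ell_\pm)} .$$

This is proved in Section 6.4. Both theorems include the states with non-real Bethe roots. We give no rate of convergence, and we do not address whether other monster potentials exist.

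### 1.1 Organization of the paper

Section 2 reviews the functional relations and earlier work. Section 3 shows that bounded energy forces all but boundedly many Bethe roots to be real and regularly spaced. Section 4 studies the functional equation obtained in the limit. Section 5 constructs the monster potentials for large $\ell$ and shows that they give isolated solutions of that equation. In Section 6 we identify the limits for large $\ell$ by deforming to free fermions, and we reach every $\ell$ by analytic continuation in the twist.

## 2 Review of the functional relations

Taking Wronskians with $\chi$ in the definition of $\mathcal T$ gives

$$\mathcal T(E)\mathcal Q(E)=e^{2\pi ip}\mathcal Q(q^2E)+e^{-2\pi ip}\mathcal Q(q^{-2}E).\tag{2.1}$$

The ODE/IM correspondence began with the recognition of (2.1) as Baxter's relation [DT99, BLZ01]. Monster potentials were introduced in [BLZ03] to describe excited states. That (2.1) is the formal limit of (1.2) is explained in [DDT07]. The convergence of the Bethe roots of low-lying states to the spectra of monster potentials is stated and used in [KL19, BKKL21], on heuristic and numerical grounds. We know of no published proof, even for the ground state.

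On the ODE side, Conti and Masoero related monster potentials at large $\ell$ to Wronskians of Hermite polynomials [CM21]. They also classified the real solutions of the limiting Bethe equations for large $p$ and $\alpha>1$ [CM23]. The case $\alpha=1$ is the subject of [MR26], and the limit $\alpha\to\infty$ that of [Deg24].

On the lattice, Kozlowski [Koz18] constructed the real particle-hole solutions and their asymptotic expansions. For $\frac12\le\Delta\le1$, the full-plane height function converges to the Gaussian free field [DKLM26]. The energies of our labels are those of the free boson, as predicted for instance in [KBP91].

We borrow several ideas. The deformation to free fermions and the sign of the resolvent kernel are due to Yang and Yang [YY66]. Step 1 of Proposition 3.3 localizes the counting equation of Destri and de Vega [DdV97]. Proposition 4.2 is a version of the dilogarithm trick of [KBP91]; see also [GJS18].

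**Notation 2.1.** We write $w=u+iv$, $\omega=\pi/\varepsilon$, $\beta=\omega-\pi$ and $\beta_0=\min(\pi,\beta)$. Roots are points of the cylinder $\mathbb C/i\omega\mathbb Z$, with $|v|\le\omega/2$. The parameter $\varepsilon$ ranges in a compact subinterval of $(0,1)$ with $\frac12$ in its interior. Constants depend only on this interval and on the energy bound $X$, unless stated otherwise. The kernels $s,K_b,G,k_v,l_v,d_v$ are described in Appendix B.

We use the following standard facts [Bax82].

- One has $\mathbf t(w)^*=\mathbf t(\bar w)$, and transposition changes $(w,\varphi)$ to $(-w,-\varphi)$.
- The shift $\varphi\mapsto\varphi+1$ changes $\mathbf t$ to $-\mathbf t$, up to unitary conjugation.
- One has $\mathbf t(-i\pi/2)=e^{2\pi in\varphi/L}U$, where $U$ is the translation.

On the line $v=-\pi/2$ the matrix $R/|\Lambda|$ is unitary. Transposition and the Phragmén–Lindelöf principle therefore give, also for complex $\varphi$,

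$$\|\mathbf t(w)\|\le2e^{\pi|\operatorname{Im}\varphi|},\qquad |v|\le\pi/2 .\tag{2.2}$$

For irrational $\varepsilon$, the Bethe vectors of the chain with generic inhomogeneities and twist form a basis [TV95, §4]. Passing to the limit, every state has a nonzero solution of (1.2) in the span of $e^{\varepsilon kw}$, $k=-M,-M+2,\dots,M$. If the top exponent is $M-2r$, the leading terms give

$$\cos(\pi\varphi-\gamma n)=\cos(\pi\varphi-\gamma n-2\gamma r).$$

For generic parameters this forces $r=0$, and likewise at the other end. Hence $Q$ has $M$ roots and is unique, and its roots are invariant under conjugation. No two roots with $u\ne0$ differ by $i\pi$, since (1.2) would then produce infinitely many roots.

Let $\mu$ be the counting measure of the roots, and put

$$\lambda=Ls,\qquad S(w)=\int_w^\infty\lambda,\qquad\rho=\mu-\lambda\,du,\qquad\mathcal N(u)=\rho(\operatorname{Re}w>u),$$

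$$A(w)=\exp\int\log\big(1-e^{2\varepsilon(y-w)}\big)\,d\rho(y),\qquad0<v<\omega .$$

The function $A$ continues analytically by the rule

$$A(w+i\omega)=e^{2\pi iS(w)}A(w).\tag{2.3}$$

**Lemma 2.2.** *With $\kappa=gn+\varphi$, relation (1.2) reads*

$$t(w)A(w)=e^{-i\pi\kappa}A(w+i\beta)\big(1+\mathfrak a(w)\big),\qquad \mathfrak a(w)=e^{2\pi i(\kappa-S(w))}\frac{A(w+i\pi)}{A(w+i\beta)} .\tag{2.4}$$

*Proof.* Let $\mathfrak a$ be the ratio of the first term on the right of (1.2) to the second. On the real line, the two expressions for $\mathfrak a$ have the same logarithmic derivative, because $s+K_\pi*s=K_{\pi/2}$. They also have the same limit at $+\infty$. By the same identity, the function

$$ie^{-i\gamma/2}b(w)\exp\int\log\frac{1-e^{2\varepsilon(y-w-i\beta)}}{1-e^{2\varepsilon(y-w)}}\,s(y)\,dy$$

has argument $0$ on the real line. Its modulus on $v=\pi/2$ is $|\operatorname{sh}(u+i\pi)|$. By reflection and Poisson's formula it equals $\Lambda$, and (2.4) follows. ∎

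We also need a real counting function on the whole cylinder. Let $\theta_b$ be the odd function that vanishes for $u=0$ and equals

$$\frac12-\frac b\omega+\frac1{2\pi}\operatorname{Im}\log\frac{1-e^{-2\varepsilon(w-ib)}}{1-e^{-2\varepsilon(w+ib)}}\qquad\text{for }u>0 .$$

It has bounded variation on horizontal lines, and $\theta_b'=K_b$ on $\mathbb R$. Put $\Phi=\theta_\pi-g+\frac12$ and

$$\xi=S_*+\Phi*\rho,\qquad S_*(w)=\operatorname{Re}S(w)\pm\big[\operatorname{Re}S\big(u+i(|v|-\beta_0)_+\big)-S(u)\big],$$

where the sign is that of $\frac12-\varepsilon$. If $w\pm i\pi$ are not roots, then

$$\xi(w)\equiv\kappa-\tfrac1{2\pi}\arg\mathfrak a(w)\pmod{\tfrac12}.\tag{2.5}$$

Indeed, each root contributes $\Phi(w-w_j)$. For $|v|>\beta_0$, the two terms in the bracket come from (2.3) and from the jump of $\Phi$ at $u=0$. Computing $\arg\mathfrak a$ from (1.2) instead, and using continuity in $u$, we find

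$$S_*=L\left(\tfrac14-\Sigma\right)\quad\text{for }u>0,\qquad\Sigma:=\theta_{\pi/2}-\theta_\pi*s .\tag{2.6}$$

## 3 A priori estimates for the Bethe roots

In this section the parameters are generic, $L$ is large and $\mathsf e\le X$. The *defect* of a state is

$$D=1+\#\{\text{non-real roots}\}+\sup|\mathcal N|\lesssim L .$$

We shall prove that $D\lesssim\sqrt D$. Let $\rho_{\mathbb R}$ be the restriction of $\rho$ to the real line. On that line $|\mathfrak a|=1$, and

$$\tfrac1{2\pi}(\arg\mathfrak a)'=\lambda-K_\pi*\rho_{\mathbb R}-\sum_{v_j\ne0}k_{v_j}(u-u_j),\tag{3.1}$$

$$\log|t(u)|=\log|1+\mathfrak a(u)|+\int l_{\operatorname{Im}y}(u-\operatorname{Re}y)\,d\rho(y).\tag{3.2}$$

**Lemma 3.1.** *i) For $|v-\pi/2|\le\beta_0/4$,*

$$|\mathfrak a(w)|\le e^{-c\lambda(u)+CD}\prod_{v_j\ne0}\big(1+\operatorname{dist}(w,w_j+i\pi)^{-1}\big).$$

*ii) If $\lambda(u)\ge D$, then $\int_u^{u+1}\log|1+\mathfrak a|\le C\,(D/\lambda(u))^{1/2}$.*

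*Proof.* i) By (2.3) and (2.4),

$$\log|\mathfrak a(w)|=2\pi\operatorname{Im}\big[S(w)-S(u+i(v-\beta)_+)\big]+\int\log\Big|\frac{\operatorname{sh}(w-y+i\pi)}{\operatorname{sh}(w-y-i\pi)}\Big|\,d\rho(y).$$

Since $2\pi\operatorname{Im}S=-L\operatorname{artanh}(\sin v/\cosh u)$, the first term is at most $-2c\lambda(u)$. The non-real roots give the product.

For real $y$ the integrand is bounded above and monotone in $|u-y|$, with at worst a logarithmic singularity. Truncate it from below at a large negative constant. This costs at most $c\lambda(u)$. The truncated kernel has bounded variation, so its integral against $\rho_{\mathbb R}$ is $O(D)$.

ii) Let $\delta=D/\lambda(u)$ and $F(\zeta)=\log|1+e^{-\delta+2\pi i\zeta}|$, and write $\mathfrak a=e^{2\pi i\zeta}$. Then $\log|1+\mathfrak a|\le F(\zeta)+\delta/2$. The function $F$ is $O(\delta^{-1/2})$ and has a bounded primitive. By (3.1), $\zeta'=\lambda+r$ with $\int_u^{u+1}|r|\lesssim D$. Write $F(\zeta)=F(\zeta)(\zeta'-r)/\lambda$ and integrate the first term by parts. ∎

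The function $t$ is bounded and analytic in $|v|\le\pi/2$, real on the real line, and decays at most exponentially. With $z$ running over its zeros in the open strip, the Poisson–Jensen formula gives

$$t(w)=\pm\prod_z\tanh\frac{z-w}2\ \exp\int\frac{\log|t(y+i\pi/2)|}{\pi\cosh(w-y)}\,dy .\tag{3.3}$$

We also use the function $Y$, analytic for $|v|<\beta_0$, defined by

$$1+Y(w)=t\left(w+\tfrac{i\pi}2\right)t\left(w-\tfrac{i\pi}2\right)=\Big(1+\mathfrak a\left(w+\tfrac{i\pi}2\right)\Big)\overline{\Big(1+\mathfrak a\left(\bar w+\tfrac{i\pi}2\right)\Big)} .$$

**Lemma 3.2.** *We have*

$$\sum_ze^{-|\operatorname{Re}z|}\cos(\operatorname{Im}z)+\int e^{-|y|}\,\big|\log|t(y+\tfrac{i\pi}2)|\big|\,dy\lesssim\frac DL .$$

*Proof.* Let $\mathcal B$ be the left side with only the negative part of the logarithm kept, and let

$$\mathcal P=\int\frac{\cosh y}{\sinh^2y}\log^+|t(y+\tfrac{i\pi}2)|\,dy .$$

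Formula (3.3) gives $\log|t(iv)|\le(\mathcal P-c\mathcal B)\cos v$. As $v\to-\pi/2$, the quotient $\log|t(iv)|/\cos v$ tends to $-2\pi\mathsf e/L$. It is therefore enough to prove $\mathcal P\lesssim D/L$.

The function $\mathfrak a$ vanishes at $i\pi/2$ to order at least $L-M\ge L/2$, and $|Y|\le C^L$ in a fixed disc about $0$. By Schwarz's lemma, a small fixed neighbourhood of $y=0$ contributes $O(e^{-cL})$ to $\mathcal P$.

On $v=\pi/2$ we have $|t|=|1+\mathfrak a|\le2$, so $\log^+|t|\le|\mathfrak a|^{1/(2D)}$. By Lemma 3.1 i) and Hölder's inequality, the integral of this over $[y,y+1]$ is $O(e^{-c\lambda(y)/D})$. Finally, $\int e^{-|y|}e^{-c\lambda(y)/D}dy\lesssim D/L$. ∎

**Proposition 3.3.** *The defect is bounded.*

*Proof.* Let $u_0=\log(L/\sqrt D)$ and $I=[-u_0,u_0]$. We have

$$-\log\Big|\tanh\frac{z-u}2\Big|\le\cos(\operatorname{Im}z)\operatorname{artanh}\operatorname{sech}(u-\operatorname{Re}z).$$

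Hence Lemma 3.2 and (3.3) give

$$\int_{\mathbb R\setminus I}\lambda+\sum_{z\in\mathbb R}\min(1,e^{u_0-|z|})\lesssim\sqrt D,\qquad\int_I\log|t|\ge-C\sqrt D .\tag{3.4}$$

Call a root *wide* if $\varepsilon>\frac12$ and $|v_j|>\beta$. Let $M'$ be the number of the other non-real roots, and put

$$\bar\rho=\rho_{\mathbb R}+\sum_{\text{wide}}d_{v_j}(u-u_j)\,du .$$

*Step 1: counting.* Every real point with $\mathfrak a=-1$ is a zero of $tQ$. So on any interval the increment of $\frac1{2\pi}\arg\mathfrak a$ exceeds the number of these zeros by at most $1$. Apply this to the level sets of a function $f\ge0$ of bounded variation that vanishes at infinity. By (3.1),

$$\int(f+K_\pi*f)\,d\rho_{\mathbb R}+\sum_{v_j\ne0}(k_{v_j}*f)(u_j)\ge-\sum_{z\in\mathbb R}f(z)-\operatorname{Var}f .\tag{3.5}$$

Given an interval $J\subset I$, let $F$ be the bounded solution of

$$F=\mathbf 1_I-\tfrac14\mathbf 1_J+\mathbf 1_{\mathbb R\setminus I}\,(G_+*F),$$

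where $G_+=\max(G,0)$. This equation is a contraction, since $\int G_+\le\frac12$. We have $0\le F\le1$, $F\le\frac12$ off $I$, and $\operatorname{Var}F\lesssim1$. Take $f=F-G*F$, so that $f+K_\pi*f=F$.

If $\varepsilon\le\frac12$, then $0\le f\le\mathbf 1_I$. If $\varepsilon>\frac12$, then $0\le f\le1/(2g)$ and $f\lesssim e^{u_0-|u|}$. In both cases the right side of (3.5) is at least $-C\sqrt D$.

By (B.1) and (B.2), $k_{v_j}*f\le1-c$ for the $M'$ roots. For wide roots, $k_{v_j}*f=d_{v_j}*F$. Subtracting (3.5) from the identity $\rho(\text{cylinder})=-n$ gives

$$n+cM'+\int(1-F)\,d\bar\rho\le C\sqrt D .$$

The measure $\bar\rho+\lambda\,du$ is positive. So $J=\emptyset$ shows that $n$, $M'$ and $|\bar\rho|(\mathbb R\setminus I)$ are $O(\sqrt D)$. A general $J$ gives $\bar\rho(J)\le C\sqrt D$. Since $\bar\rho(\mathbb R)=-n-M'$, it follows that $|\bar\rho(J)|\lesssim\sqrt D$ for every interval $J\subset\mathbb R$.

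*Step 2: wide roots.* A wide root with $u_j\notin I$ puts at least half of the mass of $d_{v_j}$ outside $I$. So there are $O(\sqrt D)$ of them.

Integrate (3.2) over $I$. We have $\int_I\log|1+\mathfrak a|\le C(1+\log D)$, by Lemma 3.1 ii) where $\lambda\ge D$ and by $|1+\mathfrak a|\le2$ elsewhere. By Step 1, the last term of (3.2) contributes

$$O(\sqrt D)+\sum_{\text{wide}}\int_I(l_{v_j}-l_0*d_{v_j})(u-u_j)\,du .$$

By (B.3), each summand is negative, and it is at most $-c$ when $u_j\in I$. Comparing with (3.4), we find $O(\sqrt D)$ wide roots in all. Thus $D\lesssim\sqrt D$. ∎

**Proposition 3.4.** *There are bounded real numbers $h_\pm$ such that, for $|u|\le\log L-C$ and $|v|\le\pi/2+c$,*

$$\log(\pm t(w))=-\frac{2\pi}L\big(h_+e^w+h_-e^{-w}\big)+O\big(L^{-3}e^{3|u|}\big).\tag{3.6}$$

*In particular $\mathsf e=h_++h_-+O(L^{-2})$ is bounded below, and $h_+-h_-\in n\varphi+\mathbb Z+O(L^{-2})$.*

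*Proof.* Apply Lemma 3.1 i) on small circles that keep a fixed distance from the boundedly many poles. The maximum principle gives $|Y|\lesssim e^{-c\lambda(u)}$ for $|v|\le\beta_0/8$.

Let $u_1=\log L-C_1$ with $C_1$ large. Then $t$ has no zeros with $|u|\le u_1$. Near the boundary of the strip this holds because $|Y|<\frac12$. Elsewhere it follows from Lemma 3.2.

In the logarithm of (3.3), the zeros and the range $|y|>u_1$ contribute series in odd powers of $e^{\pm w-u_1}$. The coefficients are real and bounded, by Lemma 3.2 and the inequality $|\cos kv|\le k|\cos v|$ for odd $k$.

For $|y|<u_1$ the density is $\frac12\log(1+Y(y))$. It is analytic, so the path can be moved away from the poles of the kernel. For $y>0$ use

$$\operatorname{sech}(w-y)=2e^{w-y}+O(|e^{3(w-y)}|),$$

and argue symmetrically for $y<0$. Since $\int e^{-k|y|}|Y|\,dy\lesssim L^{-k}$ for $k=1,3$, we obtain (3.6). The last assertions follow by evaluating (3.6) and its derivative at $-i\pi/2$. ∎

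## 4 The limiting functional equation

From now on we also use the definitions of Section 2 with

$$\lambda(w)=S(w)=e^{-w}/\pi .$$

A *configuration* is a conjugation-invariant multiset $\mu$ on the cylinder with finite defect. Its function $A$ is entire. Lemma 3.1 and formulas (2.5), (3.1) and (3.2) hold with the same proofs.

An *edge solution* with twist $\kappa\in\mathbb R$ and constant $C$ is a configuration of defect at most $C$ such that the function $t=\tau$ defined by (2.4) is entire and satisfies

$$|\log(\pm\tau(w))+2\pi he^w|\le Ce^{3u}\qquad\text{for }u\le-C,\ |v|\le\pi/2,\tag{4.1}$$

for some real $h$ with $|h|\le C$. It is *reduced* if no two roots differ by $i\pi$.

If two roots do differ by $i\pi$, then (2.4) shows that their whole orbit under $w\mapsto w+i\pi$ consists of roots. This orbit is finite and contributes an $i\pi$-periodic factor to $A$. Removing such orbits gives a reduced edge solution with the same $\tau$ and $\kappa$, and a comparable constant.

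**Lemma 4.1.** *Consider a sequence with convergent $(\varepsilon,\kappa)$ consisting either of (a) states at generic parameters with $\mathsf e\le X$ and $L\to\infty$, in the variable $w-\log L$, or of (b) edge solutions with a common constant.*

*Along a subsequence, a bounded number $r$ of roots tend to $+\infty$, and the others converge on compact sets to an edge solution with twist $\kappa+2gr$. The functions $t$ converge locally uniformly to its $\tau$. In case (a), $h=\lim h_+$ and*

$$r(\kappa+gr)\in\mathbb Z .\tag{4.2}$$

*Proof.* The defects are bounded, so the roots converge along a subsequence. After removing the $r$ escaping factors, the functions $A$ converge locally uniformly. To see this, separate the roots in a compact set and integrate the remainder by parts against the bounded function $\mathcal N$.

After normalization, the escaping factors tend to $e^{-2\varepsilon rw}$. This shifts the twist in (2.4) by $2gr$. The functions $t$ converge away from the roots, hence everywhere by the maximum principle. Estimate (4.1) passes to the limit, in case (a) from (3.6).

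In case (a), multiply the equations $\mathfrak a(w_j)=-1$ over the escaping roots. Their mutual factors give $(-1)^re^{2\pi igr^2}$. The remaining factors tend to $e^{2\pi ir\kappa}$. This is (4.2). ∎

### 4.1 The momentum and a sum rule

For real $u\ll0$, the function $\xi-S$ has bounded derivatives, so $\xi$ is strictly decreasing. We say that a configuration has *momentum* $p$ if

$$\mu(\operatorname{Re}w>u)=\left\lfloor\xi(u)-2p+\tfrac12\right\rfloor\qquad\text{for almost all }u\ll0 .$$

An edge solution has a momentum, with $2p-\kappa\in\frac12\mathbb Z$. Indeed $\tau\ne0$ for $u\ll0$, so the roots there are simple and are exactly the points where $\mathfrak a=-1$.

Introduce the measure $\eta=-d\xi|_{\mathbb R}-\mu$ and its tail $\mathcal H(u)=\eta(\operatorname{Re}w>u)$. For $u\ll0$ we have $\mathcal H=2p+\varsigma$, where

$$\varsigma=\xi-2p-\left\lfloor\xi-2p+\tfrac12\right\rfloor$$

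is a sawtooth of mean zero. Two integrations by parts give

$$\Big|\int F\varsigma\Big|=O\big(e^{2u}\|F\|_{C^2}\big)\qquad\text{if }\operatorname{supp}F\subset[u,u+1],\ u\ll0 .\tag{4.3}$$

As $u\to-\infty$ we have $\mathcal N+K_\pi*\mathcal N=-\mathcal H+o(1)$, with equality when all roots are real. Therefore

$$\mathcal N(u+\cdot)\longrightarrow-p/g\qquad\text{weakly as }u\to-\infty .\tag{4.4}$$

**Proposition 4.2.** *A reduced edge solution satisfies*

$$2p-\kappa\in\mathbb Z,\qquad h\in\frac{p^2}g-\frac1{24}+\frac12\mathbb Z .$$

*Proof.* Fix a smooth step function $\vartheta$, equal to $0$ for $u\le0$ and to $1$ for $u\ge1$. Put

$$\eta_a=\vartheta(u-a)\eta,\qquad\langle F\rangle=\lim_{a\to-\infty}\int F\,d\eta_a .$$

By (4.3) the limit exists if $F$ and its derivatives are $O(e^{-u})$ for real $u\ll0$. In particular $\langle1\rangle=2p$. We compute $\langle\xi\rangle$ in two ways.

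*First computation.* Let $\zeta=\xi-2p$. By (2.5), $\zeta\in\frac12\mathbb Z$ at every root. For $u\ll0$, modulo a constant in $\frac12\mathbb Z$,

$$\int_{\operatorname{Re}w>u}\zeta\,d\eta\equiv\tfrac12\zeta^2-2p^2-\tfrac12\lfloor\zeta+\tfrac12\rfloor^2=\zeta\varsigma-\tfrac12\varsigma^2-2p^2 .$$

Here we used that $\xi$ takes the midpoint value at its jumps. Averaging against $\vartheta'(u-a)$ gives

$$\langle\xi\rangle\equiv2p^2-\tfrac1{24}\pmod{\tfrac12}.\tag{4.5}$$

*Second computation.* For a measure $\sigma$ on the cylinder, let $\mathcal K\sigma=d(\Phi*\sigma)|_{\mathbb R}$. Then $\eta=-(1+\mathcal K)\rho$. On finite measures, $1+\mathcal K$ has the inverse $1-(1-G*)\mathcal K$, and it multiplies total masses by $2g$.

Put $\rho_a=-(1+\mathcal K)^{-1}\eta_a$. Its mass tends to $-p/g$. Since $\theta_\pi$ is odd,

$$\int\theta_\pi*\rho_a\,d\eta_a=-\iint\theta_\pi(w-y)\,d\rho_a\,d\rho_a-\tfrac12\big[(\theta_\pi*\rho_a)^2\big]_{-\infty}^{\infty}=0 .$$

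The tail of $\rho-\rho_a$ is $-(1-G*)$ applied to the tail of $\eta-\eta_a$. The latter is bounded and vanishes for $u>a+1$. Its integrals over intervals of length at most $1$ tend to zero uniformly. Hence $\Phi*(\rho-\rho_a)\to0$ uniformly on $\mathbb R$ with all derivatives, and also at each non-real root. Consequently

$$\langle\xi-S_*\rangle=\langle\Phi*\rho\rangle=\left(\tfrac12-g\right)\Big(-\frac pg\Big)2p=2p^2-\frac{p^2}g .\tag{4.6}$$

It remains to identify $\langle S_*\rangle$. By (2.4) and Lemma 3.1 i), modulo $\frac12$,

$$\tfrac1{2\pi}\arg\tau\left(u+\tfrac{i\pi}2\right)\equiv-\frac\kappa2+\Big(\theta_{\pi/2}-\frac g2\Big)*\rho\,(u)+o(e^u).$$

Integration by parts gives $\theta_{\pi/2}*\rho_a=-\Sigma*\eta_a$ on $\mathbb R$. So the convolution above equals $p-\langle\frac14-\Sigma(\cdot-u)\rangle$. By (2.6), (4.3) and dominated convergence, this is

$$p-e^u\big(\langle S_*\rangle+o(1)\big)\qquad\text{as }u\to-\infty .$$

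Comparison with (4.1) gives $2p-\kappa\in\mathbb Z$ and $\langle S_*\rangle=h$. Now combine (4.5) and (4.6). ∎

### 4.2 Loss of roots at infinity

**Lemma 4.3.** *In case (b) of Lemma 4.1, let $p_j$ be the momenta of the sequence and $p'$ that of the limit. Then $\limsup p_j\le p'-gr$. If $p_j\to p'$, the non-real roots stay in a compact set.*

*Proof.* Integrate (3.2) for the $j$-th solution over $(-\infty,a]$, where $a\ll0$. The left side gives $O(e^a)$. The term $\log|1+\mathfrak a|$ gives at most $Ce^{a/2}$, by Lemma 3.1 ii). Evaluate the last term with (B.4) and (4.4), letting $j\to\infty$ and then $a\to-\infty$. We obtain

$$\pi^2(p'-gr-p_j)\ge\pi\sum\min(|v|,\beta_0)-o(1),$$

where the sum runs over the non-real roots that tend to $-\infty$. This proves the first claim.

If $p_j\to p'$, the imaginary parts of these roots tend to zero. Then, in the region $u\le-C$, $|v|\le\beta_0/2$, we have

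$$\log|\mathfrak a|=-2e^{-u}\sin v+O(|v|),$$

which is nonzero for $v\ne0$. Since $\mathfrak a=-1$ at any root in this region, all such roots are real. ∎

## 5 Monster potentials with large angular momentum

Fix $N\ge0$. In this section $\ell\ge\ell_0$, where $\ell_0$ is large and depends on $N$ and on the range of $\alpha$.

### 5.1 Construction of the potentials

Let $\mathcal C_N$ be the Calogero–Moser space. It consists of the $N\times N$ matrices $\mathsf X,\mathsf Z$, a column $\mathsf i$ and a row $\mathsf j$ with $[\mathsf X,\mathsf Z]+1=\mathsf{ij}$, modulo $GL_N$. It is smooth and symplectic [Wil98].

The function $\operatorname{tr}(\mathsf X^2-\mathsf Z^2)$ generates a $\mathbb C^*$-action whose fixed points are indexed by the partitions of $N$. At these points, the polynomials $\det(y-\mathsf X)$ are the pairwise distinct monic Hermite Wronskians of degree $N$ [Wil98, FV24]. Since the fixed points are isolated, they are non-degenerate critical points.

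**Lemma 5.1.** *Let $W$ be analytic on a disc containing the spectrum of $\mathsf X$, and let $(\mathsf X,\mathsf Z)$ be a critical point of $\operatorname{tr}(W(\mathsf X)-\mathsf Z^2)$. Then, for every $E$, all solutions of the Schrödinger equation with potential $W-2\partial_y^2\log\det(y-\mathsf X)$ are meromorphic on the disc.*

See Appendix A for the proof.

Put $x=x_0(1+\delta y)$, where

$$x_0^{2\alpha+2}=\ell(\ell+1)/\alpha,\qquad\delta^{-4}=(2\alpha+2)\ell(\ell+1),$$

and take $P(z)=\det\big(z-x_0^{2\alpha+2}(1+\delta\mathsf X)^{2\alpha+2}\big)$. Up to a constant,

$$(x_0\delta)^2V=W_{\mathsf X}(y)-2\partial_y^2\log\det(y-\mathsf X),\qquad W_{\mathsf X}=y^2+O(\delta),$$

on a fixed large disc, with $W_{\mathsf X}$ analytic in all variables.

Consider the differential of $\operatorname{tr}(W(\mathsf X)-\mathsf Z^2)$ at fixed $W$, evaluated at $W=W_{\mathsf X}$. By the implicit function theorem, this one-form has exactly one zero near each fixed point. By uniqueness, the corresponding $P$ is real. Lemma 5.1 and the symmetry $(x,E)\mapsto(qx,q^{-2}E)$ show that it defines a monster potential.

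We obtain $\operatorname{par}(N)$ distinct monster potentials, analytic in $(\alpha,\ell)$, where $\operatorname{par}(N)$ is the number of partitions of $N$.

**Lemma 5.2.** *For fixed $\alpha$, these polynomials are algebraic functions of $\ell$ without poles. All their values define monster potentials.*

*Proof.* Trivial monodromy at a pole amounts to finitely many algebraic conditions on the Laurent coefficients. They include the vanishing of the coefficients of order $\pm1$ [DG86]. So monster potentials form a constructible set in $(P,\ell)$, and $V^2$ has no residues.

Suppose that $\ell$ stays bounded while a pole $x_1$ of largest modulus tends to infinity. Along a subsequence, write $V=W+\sum2(x-x_k)^{-2}$, summing over the poles with $x_k/x_1\to1$. Then $W=x^{2\alpha}+O(x_1^{-2})$ on a disc of radius $c|x_1|$ about $x_1$. The sum of the residues of $V^2$ there is $4\sum W'(x_k)$, which is nonzero. This is a contradiction.

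So the fibres over $\ell$ are locally bounded, hence finite. Triviality of the monodromy passes to limits, which proves the last claim. ∎

For $\ell<\ell_0$ we define the potentials by continuation along the real axis, passing above branch points. The next proposition labels them by partitions.

### 5.2 Their spectra

An *eigenvalue* is a value of $E$ for which $\chi$ decays at $+\infty$. This definition also makes sense for resonant $\alpha$.

**Lemma 5.3.** *Locally uniformly in $(\alpha,\ell)$, the eigenvalues of large modulus are simple and positive, and the number of eigenvalues with $|E|\le R$ is $BR^{1/2\varepsilon}/\pi+O(1)$.*

*For non-resonant $\alpha$, the function $\mathcal Q$ has finite order. On each ray other than the positive one,*

$$\log|\mathcal Q(E)|\le\frac{\operatorname{Re}B(-E)^{1/2\varepsilon}}{\sin(\omega/2)}+O(|E|^{1/2}).$$

This is also proved in Appendix A. In the variable $w$, with $E=(e^{-w}/B)^{2\varepsilon}$, the nonzero eigenvalues therefore form a configuration.

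For any configuration and non-resonant $\alpha$, (2.3) shows that

$$\widetilde{\mathcal Q}(E)=A(w)\exp\frac{e^{-w+i\omega/2}}{\sin(\omega/2)}\tag{5.1}$$

is an entire function of $E$ of finite order, equal to $1$ at $E=0$. By direct substitution, (2.4) with $\kappa=2p$ is equivalent to (2.1) for $\widetilde{\mathcal Q}$, where

$$\tau(w)=\exp\Big(-2\tan\frac\pi{2\alpha}\;e^{-w}\Big)\mathcal T(E).\tag{5.2}$$

**Proposition 5.4.** *The potentials can be labelled by the partitions $\nu$ of $N$ so that the following holds. All eigenvalues are simple and positive. The corresponding configuration $\mu_\nu=\{w_1>w_2>\cdots\}$ satisfies*

$$\xi(w_k)=2p+k-\tfrac12-\nu_k,\qquad k\ge1 .\tag{5.3}$$

*If $\varepsilon\le\frac12$, then also $\xi'\le-1$ on $(-\infty,w_1+1]$.*

*Proof.* First let $\alpha=1$ and let $\ell$ be an integer. The monodromy is then also trivial at $0$. By Oblomkov's theorem [Obl99], $x^{\ell(\ell+1)/2}P(x^4)$ is the Hermite Wronskian of a partition $\varpi$.

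The eigenvalues on the whole line are $2j+1$, where $j$ runs over the numbers $k-1-\varpi^T_k$, $k\ge1$ [CM21, §3]. They are simple, by Crum's formula for the norms. The eigenfunction has parity $(-1)^j$, so our eigenvalues are those with $j\equiv\ell+1\pmod 2$.

The order of vanishing at $0$ and the symmetry $x\mapsto ix$ show that $\varpi$ is self-conjugate with 2-core $(\ell,\dots,1)$ [FHV12]. Its 2-quotient is therefore of the form $(\nu,\nu^T)$ with $|\nu|=N$, and the eigenvalues are

$$E_k=2\ell+3+4(k-1-\nu_k).$$

Since $\nu$ determines $P$, each partition of $N$ occurs once. At $\alpha=1$ we have $\xi=E/4$, so (5.3) holds.

We now vary $(\alpha,\ell)$. By reality and Lemma 5.3, the set where the spectrum is simple and positive is open. On this set, for non-resonant $\alpha$, the quotient $\mathcal Q/\widetilde{\mathcal Q}$ is the exponential of a polynomial. It is at most $\exp O(|E|^{1/2})$ on all rays but one, so it is constant.

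Hence (2.1) gives $\xi(w_k)-2p+\frac12\in\mathbb Z$. By continuity this also holds for resonant $\alpha$. So (5.3) holds on the component containing the starting point.

This component is closed. Two eigenvalues cannot merge, because their values of $\xi$ differ. Suppose that the lowest $r$ tend to $0$. Summing their equations (5.3) and using $\Phi(w)+\Phi(-w)=1-2g$ gives

$$2pr+gr^2=\nu_1+\dots+\nu_r .$$

This is impossible for $2p\ge N$.

Finally, let $\varepsilon\le\frac12$, and assume that $\xi'\le0$ on $(-\infty,w_1]$. By (5.3), $\mathcal H(u)=\xi(\max(u,w_1))+O(1)$, with constants independent of $p$. We have $\xi=S+G*\mathcal H$, where $G\ge0$ and $\int G\le\frac12$. Therefore

$$\xi'\le-S+\tfrac12\sup(\xi')_++C,$$

which implies $\xi'\le-S+2C$. In turn this gives $\xi(w_1)\le S(w_1)+\frac12\xi(w_1)+C$, that is, $S(w_1)\ge p-C$.

For large $p$ we conclude that $\xi'\le-1$ on $(-\infty,w_1+1]$. The assumption is thus both open and closed in the parameters. It holds at $\varepsilon=\frac12$, where $\xi=S$. ∎

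By (5.3), $\mu_\nu$ has momentum $p$. It defines, through (2.4) with $\kappa=2p$, an entire function $\tau_\nu=\tau_\nu(\varepsilon,p)$ that is continuous in the parameters. For non-resonant $\alpha$, it is related to $\mathcal T_\nu$ by (5.2).

### 5.3 These solutions are isolated

**Lemma 5.5.** *Let $\tilde\mu$ be a configuration with momentum $p'$, and let $r\ge0$ be an integer with $p'-gr\ge p$. If $\tilde\mu$ satisfies (2.4) with twist $2p+2gr$ and $t=\tau_\nu$, then $\tilde\mu=\mu_\nu$ and $r=0$. In particular, the $\tau_\nu$ are pairwise distinct.*

*Proof.* Let $A$ be the function of $\mu_\nu$, and let $\tilde A$ be $e^{-2\varepsilon rw}$ times that of $\tilde\mu$. They solve the same difference equation. By (2.3) and (2.4), the function

$$W(w)=A(w+i\pi)\tilde A(w)-A(w)\tilde A(w+i\pi)$$

satisfies $W(w+i\beta)=e^{4\pi ip}W(w)$.

If $W\not\equiv0$, then $\int_0^\beta\log|W(u+iv)|\,dv$ is a convex function of $u$. It is bounded above as $u\to+\infty$. By (4.4), it is at most $2\varepsilon\beta(p+p'-gr)u/g+o(|u|)$ as $u\to-\infty$, so it tends to $-\infty$ there. No convex function behaves in this way.

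Hence $\tilde A/A$ is $i\pi$-periodic. Its poles can only be real modulo $i\omega$, so it has none. Thus $\tilde\mu\ge\mu_\nu$. By (4.4), the number of additional roots is $(p-p')/g\le-r$. So there are none, and $r=0$. ∎

**Proposition 5.6.** *Let $(\varepsilon_j,p_j)\to(\varepsilon,p)$. Consider edge solutions with these parameters, with twist $2p_j$, momentum $p_j$ and a common constant. If their functions $\tau^{(j)}$ tend to $\tau_\nu(\varepsilon,p)$, then $\tau^{(j)}=\tau_\nu(\varepsilon_j,p_j)$ for large $j$.*

*Proof.* By Lemmas 4.1, 4.3 and 5.5, the configurations tend to $\mu_\nu$. No root escapes to $+\infty$, and no non-real root escapes to $-\infty$. Since $\mu_\nu$ is real and simple, all roots are real for large $j$.

They satisfy (5.3). For bounded $k$ this follows from convergence and integrality. For the remaining $k$, the values $\xi(w_k)$ are consecutive, because $\xi$ is monotone and $\tau^{(j)}\ne0$ there.

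We must show that these roots $\tilde w_k$ coincide with the roots $w_k$ of $\mu_\nu(\varepsilon_j,p_j)$. For both configurations, $\xi-S=G*\mathcal H=2p_j\int G+O(e^{cu})$. Hence $\sum|w_k-\tilde w_k|<\infty$. If $\varepsilon_j=\frac12$, then $\xi=S$ and there is nothing to prove.

If $\varepsilon_j>\frac12$, we use a comparison argument as in [Av04]. Here $\xi(w_k)=\sum_l\Phi(w_k-w_l)$, and $\Phi$ is strictly decreasing on $\mathbb R$. If the configurations differ, we may assume that $w_k-\tilde w_k$ attains a positive maximum at $k$. Then $\xi(w_k)<\tilde\xi(\tilde w_k)$, contradicting (5.3).

If $\varepsilon_j<\frac12$, then for large $j$ both counting functions decrease on a half-line containing all the roots, by Proposition 5.4. On that half-line, the number of roots to the right of $u$ is the same nondecreasing function of $\xi(u)$ for both configurations. With $f=\mathcal N-\tilde{\mathcal N}\in L^1\cap L^2$, we get

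$$0\le\int f\,(\xi-\tilde\xi)=-\int f\,(K_\pi*f).$$

The Fourier transform of $K_\pi$ is positive, so $f=0$. ∎

## 6 The scaling limit

### 6.1 Energy levels

For integers $m,k$ put

$$\Gamma_{m,k}(\varepsilon,\varphi)=\frac{gn^2}2+\frac{(m+\varphi)^2}{2g}-\frac1{12}+k .$$

Take states with $L\to\infty$, $\mathsf e\le X$ and convergent parameters. At fixed $L$ the states depend continuously on the parameters, so we may assume that these are generic.

Apply Lemma 4.1, reduce the limit, and apply Proposition 4.2. We get $2p=\kappa+2gr+m$ with $m$ a bounded integer. By (4.2),

$$h\equiv\frac{(\kappa+m)^2}{4g}-\frac1{24}\pmod{\tfrac12}.$$

By Proposition 3.4, $\mathsf e$ tends to some $\Gamma_{m,k}$. Therefore, uniformly on compact sets of parameters, every energy below $X$ is within $o(1)$ of one of finitely many levels $\Gamma_{m,k}$.

Two levels meet along a line that is a graph over the $\varepsilon$-axis. So does the set where $r(\kappa+gr)$ equals a given integer, for $r\ge1$. We call the finitely many relevant lines *exceptional*. Away from them, the argument just given shows:

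(∗) If $\mathsf e\to\Gamma_{0,k}$, then every limit of $t(\log L+w)$ comes from an edge solution with twist $\kappa$, momentum $\kappa/2$ and a uniform constant.

Next we control the dependence on the twist. From the formula for $H$,

$$\mathbf e(\varphi+\zeta)=\mathbf e(\varphi)+\zeta\mathbf J+O(\zeta^2),\qquad\zeta\in\mathbb C,\ |\zeta|\le1,$$

in operator norm, uniformly in $L$. The lower bound of Proposition 3.4 at $\zeta=\pm1$ gives $\pm\mathbf J\le\mathbf e(\varphi)+C$.

Put $\mathbf R(\zeta)=(\mathbf e(\varphi+\zeta)+C+1)^{-1}$. Then $\|\mathbf R(0)^{1/2}\mathbf J\mathbf R(0)^{1/2}\|\le1$. Hence $\mathbf R(\zeta)$ is analytic and bounded on a disc independent of $L$.

**Lemma 6.1.** *Fix $N_\pm\ge0$ and restrict to the eigenspace $U=e^{2\pi i(N_+-N_-)/L}$. Away from the exceptional lines and for large $L$, exactly $\operatorname{par}(N_+)\operatorname{par}(N_-)$ states have energy near $\Gamma_{0,N_++N_-}$. These account for all states near the levels $\Gamma_{0,k}$.*

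*Proof.* At $\varepsilon=\frac12$ the chain consists of free fermions. A state is a set of $M$ momenta

$$k_j=2\pi(I_j-\varphi)/L,\qquad I_j\in\mathbb Z+\tfrac{M+1}2 .$$

It has $H=-\sum\cos k_j$ and $e^{-w_j}=\tan(\pi/4-k_j/2)$. The states of bounded energy come from consecutive $I_j$ centred at $-m$. The top entries are moved up by the parts of a partition $\nu_+$, and the bottom entries are moved down by those of $\nu_-$. Expanding in $1/L$ gives the lemma at $\varepsilon=\frac12$.

In each eigenspace of $U$, the number of states near a given level is locally constant away from the exceptional lines. We can reach $\varepsilon=\frac12$ by a path that crosses these lines only in the $\varphi$-direction.

At a crossing, the levels involved have distinct slopes in $\varphi$. Let $\Pi$ be the spectral projection onto their cluster. By the uniform analyticity of $\mathbf R$, its eigenvalues in the cluster are

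$$r_0+\zeta a_i+O(\zeta^2)+o(1),$$

where the $a_i$ are the eigenvalues of $\Pi\mathbf R'(0)\Pi$. The errors do not depend on the rank of $\Pi$. Fix a small $\zeta$ and take $L$ large. The multiplicity of a level at $\zeta$ and at $-\zeta$ then equals the number of $a_i$ near the corresponding slope. So it is unchanged by the crossing. ∎

### 6.2 Analytic dependence on the twist

Fix $N_\pm$ and the eigenspace of Lemma 6.1. To a state we attach the pair $\tau_\pm(w)=t(\pm(\log L+w))$. By (2.2), both functions lie in the compact metrizable space of analytic functions bounded by $2$ on $|v|<\pi/2$.

**Lemma 6.2.** *Let $L\to\infty$ and $\varepsilon_L\to\varepsilon$. Along a subsequence, for every non-exceptional $\varphi$, the pairs of the states near $\Gamma_{0,N_++N_-}$ converge to a multiset $\mathfrak F(\varphi)$.*

*For every polynomial $F$ in finitely many values of $\tau_\pm$, the sum of $F$ over $\mathfrak F(\varphi)$ extends analytically to all real $\varphi$. This defines $\mathfrak F(\varphi)$ for all $\varphi$. Where levels cross, the pairs in the cluster converge to the union of the corresponding multisets.*

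*Proof.* Near any $\varphi_0$, let $\Pi(\zeta)$ be the Riesz projection of $\mathbf R(\zeta)$ onto the cluster. Its rank is bounded, by Lemma 6.1 and the symmetry $\varphi\mapsto\varphi+1$. By (2.2), the traces

$$\operatorname{tr}\big[\Pi\,\mathbf R^k F(\mathbf t)\big],\qquad k\ge0,$$

are analytic and uniformly bounded on a fixed disc. Extract limits for a countable dense set of $F$.

For real $\zeta\ne0$, the limit has the form $\sum_\Gamma(\Gamma+C+1)^{-k}F_\Gamma$, where $F_\Gamma$ is the limiting sum over the level $\Gamma$. Solving this Vandermonde system shows that each $F_\Gamma$ is meromorphic at $\zeta=0$. It is bounded for real $\zeta$, so it is analytic. Convergence of all these sums is convergence of multisets. ∎

We call $\mathfrak F$ a *limit family* at $\varepsilon$.

### 6.3 The Stokes multipliers and proof of Theorem 1.1

*Step 1: one edge, large twist.* Say that a limit family is *regular* on an interval of large $\varphi$ if its first components are the functions $\tau_\nu(\varepsilon,\kappa/2)$ with $|\nu|=N_+$, each repeated $\operatorname{par}(N_-)$ times.

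At $\varepsilon=\frac12$, the formulas in the proof of Lemma 6.1 give the limiting roots

$$e^{-w_k}/\pi=\kappa+k-\tfrac12-(\nu_+)_k .$$

This is (5.3), so the free fermion family is regular.

Given $\varepsilon_0$, choose a small closed rectangle $U_1\times U_2$ that avoids the exceptional lines. Here $U_1$ is a neighbourhood of $\varepsilon_0$, and $U_2$ consists of large $\varphi$. By (∗), Proposition 5.6 and compactness, there is $\delta>0$ with the following property. On the rectangle, every limit of $\tau_+$ within distance $\delta$ of some $\tau_\nu$ equals $\tau_\nu$.

For large $L$, no state then has $\tau_+$ at distance exactly $\delta/2$ from $\tau_\nu$. So the number of states within that distance is constant on the rectangle.

Suppose that, for one $\varepsilon\in U_1$, all limit families with $\varepsilon_L\equiv\varepsilon$ are regular on $U_2$. Then this number is $\operatorname{par}(N_-)$ for large $L$. Hence all limit families at all points of $U_1$ are regular on $U_2$.

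For non-resonant $\alpha$, $\tau_\nu$ is analytic in $\varphi$. By Lemma 6.2, regularity on one interval then implies regularity for all large $\varphi$. Cover the range of $\varepsilon$ by finitely many intervals $U_1$, and pass from one to the next at non-resonant points. It follows that every limit family is regular on some interval, which can be chosen to depend only on $\varepsilon$.

*Step 2: one edge, any twist.* By Lemma 6.2, the multiset of first components is now independent of the subsequence for all $\varphi$. Outside a discrete set of $\varphi$, it has $\operatorname{par}(N_+)$ distinct elements, each of multiplicity $\operatorname{par}(N_-)$.

For non-resonant $\alpha$, continue the identity of Step 1 just above the real $\varphi$-axis. By Lemmas 5.2 and 6.2, these elements are the functions (5.2) with $\mathcal T=\mathcal T_\nu(E;\ell_+)$, for every real $\varphi$. Transposition gives the same statements for the second components, with $N_-$ and $\ell_-$.

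*Step 3: both edges.* We claim that $\mathfrak F(\varphi)$ is the Cartesian product of these two families of functions. This holds for free fermions.

Given $\varepsilon_0$, choose a non-exceptional $\varphi_0$ at which each family consists of distinct functions. For parameters near $(\varepsilon_0,\varphi_0)$ and large $L$, every pair lies close to a point of the product. The number of pairs near each point is therefore constant.

By Lemma 6.2, the claim at a nearby $\varepsilon$ is equivalent to all these numbers being $1$ for large $L$. So it holds for all $\varepsilon$, by connectedness.

This proves the theorem for the labels with $m=0$. The symmetry $\varphi\mapsto\varphi+1$ gives the other labels and the sign $(-1)^m$. Lemmas 6.1 and 6.2 show that no state is missing, also where levels cross. Lemma 4.1 extends the convergence from the strip to the whole plane. ∎

### 6.4 The spectral determinants and proof of Theorem 1.2

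By symmetry it is enough to treat the sign $+$. Here $2p=gn+\varphi+m$.

We first check that $P(0)\ne0$. If $P$ vanishes to order $r$ at $0$, the exponents at $x=0$ correspond to a momentum $p'$ with $p'^2=p^2+gr$. Then $\mathcal T(0)=2\cos2\pi p'$. On the other hand, $\mathcal T(0)=2\cos2\pi p$ by continuation in $\ell$. Hence $p'\in\pm p+\mathbb Z$, and genericity forces $r=0$.

So $\mathcal Q$ is defined. It is not identically zero, since $\chi$ cannot be proportional to both $\psi_0$ and $\psi_1$.

By (4.2), no Bethe root escapes to $+\infty$. Take any limiting configuration. By Theorem 1.1, its function (5.1) solves (2.1) with $\mathcal T=\mathcal T_{\nu_+}$.

For generic parameters, $\cos2\pi(p+gk)\ne\cos2\pi p$ for all $k\ge1$. So a power series solution of (2.1) is determined by its constant term. Therefore $\mathcal Q(0)\ne0$ and $\widetilde{\mathcal Q}=\mathcal Q/\mathcal Q(0)$. This proves i).

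If $\alpha>1$, then $1/(2\varepsilon)<1$. By Proposition 3.3, at most $C(1+R^{1/2\varepsilon})$ of the $E_j^+$ have modulus below $R$. So the products converge to the canonical product over the limiting roots. By Hadamard's theorem this product is $\widetilde{\mathcal Q}$, which proves ii). ∎

## A Proofs of Lemmas 5.1 and 5.3

*Proof of Lemma 5.1.* The Lagrange conditions provide a matrix $\mathsf M$ with

$$[\mathsf X,\mathsf M]=2\mathsf Z,\qquad[\mathsf Z,\mathsf M]=W'(\mathsf X),\qquad\mathsf{Mi}=0,\qquad\mathsf{jM}=0 .$$

Let $\mathsf R=(y-\mathsf X)^{-1}$. The potential is $W+2\,\mathsf{jR}^2\mathsf i$. Consider the functions

$$\psi=f+\mathsf{jRc},\qquad\text{with }f\text{ analytic},\quad\mathsf c\in\mathbb C^N,\quad\mathsf{Zc}+f(\mathsf X)\mathsf i=0 .\tag{A.1}$$

Using $\mathsf R(\mathsf{ij}-1)\mathsf R=[\mathsf R,\mathsf Z]$ and $2\mathsf{RZR}=[\mathsf R,\mathsf M]$, we find that the Schrödinger operator minus $E$ maps $\psi$ to $\tilde f+\mathsf{jR}\tilde{\mathsf c}$, where

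$$\tilde{\mathsf c}=2f'(\mathsf X)\mathsf i+(W(\mathsf X)-E-\mathsf M)\mathsf c,$$

$$\tilde f=-f''+(W-E)f+2\,\mathsf{jR}^2\big(f-f(\mathsf X)-f'(\mathsf X)(y-\mathsf X)\big)\mathsf i+\mathsf{jR}\big(W-W(\mathsf X)\big)\mathsf c .$$

The constraint in (A.1) is preserved. In $\mathsf Z\tilde{\mathsf c}+\tilde f(\mathsf X)\mathsf i$, the terms containing $W$ and $E$ cancel. By Cauchy's formula, it suffices to check the remaining terms for $f=(z-y)^{-1}$. With $\mathsf S=(z-\mathsf X)^{-1}$, they are

$$2\mathsf{ZS}^2\mathsf i+\mathsf{MSi}-2\mathsf S^3\mathsf i+2\,\mathsf{Si}\,\mathsf{jS}^2\mathsf i .$$

This vanishes because $\mathsf{MSi}=-2\mathsf{SZSi}$ and $[\mathsf S,\mathsf Z]=\mathsf S(\mathsf{ij}-1)\mathsf S$.

Let $f''$ and $\tilde f$ range in the Bergman space of a slightly smaller disc. The map $(f,\mathsf c)\mapsto(\tilde f,\tilde{\mathsf c})$ is a compact perturbation of $(-f'',\mathsf c)$, so it has index $2$. The constraint has the same codimension in source and target. Hence the restricted map has a kernel of dimension at least $2$.

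Finally, $\psi$ determines $(f,\mathsf c)$. If $\psi=0$, then $f=0$, $\mathsf{Zc}=0$ and $\mathsf{jX}^k\mathsf c=0$ for all $k$. This gives $\mathsf{ZX}^k\mathsf c=k\mathsf X^{k-1}\mathsf c$, which in finite dimension forces $\mathsf c=0$. So there are two independent meromorphic solutions. ∎

*Proof of Lemma 5.3.* Let $V_0$ be the ground state potential. The poles near the positive axis lie well inside a disc with centre $x_0$ and radius $cx_0$. Let $[x_-,x_+]$ be its real diameter.

Put $\tilde V=V_0$ on this interval and $\tilde V=V$ on the rest of the half-line. Then $|\tilde V-V_0|\le Cx^{-2}$, with $C$ independent of $\ell$. By the min–max principle and the Bohr–Sommerfeld asymptotics for $V_0$, the self-adjoint problem for $\tilde V$ has the stated counting function.

Let $k=\sqrt E$ be large. On the boundary circle there are solutions

$$\phi_\pm=e^{\pm ik(x-x_0)}\big(1+O(1/k)\big),$$

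with the corresponding estimate for the derivative. To construct them, impose Cauchy data at the point where the exponential is smallest. Then solve the Volterra equation along both half circles, on which its modulus increases. The two continuations agree because the monodromy is trivial.

Put $\phi^*(x)=\overline{\phi(\bar x)}$, and consider the Hermitian form $\int_{x_-}^{x_+}\phi\,\phi^*dx$ on solutions, taken along either half circle. In the basis $\phi_\pm$, its diagonal entries are asymptotic to

$$\int_{x_-}^{x_+}e^{\mp2\operatorname{Im}k\,(x-x_0)}\,dx .$$

Choosing the suitable half circle shows that the other entries are $O(1/(1+|\operatorname{Re}k|))$. So the form is positive definite for large $|k|$.

Hence $\int_0^\infty\chi\chi^*dx>0$ at each large eigenvalue. Green's formula shows that the eigenvalue is real and simple. There are no large negative eigenvalues, because there $\chi'/\chi\sim|k|$ at $x_+$, while the decaying solution has a negative logarithmic derivative.

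For large positive $E$, consider the difference at $x_+$ of the Prüfer angles of $\chi$ and of the decaying solution. By the positivity just proved, it crosses $\pi\mathbb Z$ in one direction only. The transfer matrices of $V$ and $\tilde V$ across $[x_-,x_+]$, acting on $(\phi,\phi'/k)$, agree up to $O(1/k)$. So the two counting functions differ by $O(1)$.

Finally, on a ray other than the positive one, the Liouville–Green approximation holds uniformly on $[x_+,\infty)$. It gives

$$\log\psi(x_+,E)=(-E)^{1/2\varepsilon}\int_0^\infty\sqrt{1+x^{2\alpha}}\,dx+O(|k|).$$

The integral is defined by analytic continuation in $\alpha$ and equals $B/\sin(\omega/2)$. Gronwall's inequality shows that $\chi(x_+,E)$ is $O(e^{C|k|})$ and that $\psi(x_+,E)$ has finite order. The same bounds hold for the derivatives, and the claims about $\mathcal Q$ follow. ∎

## B Kernels

Let

$$s(w)=\frac1{2\pi\cosh w},\qquad K_b(w)=\frac\varepsilon\pi\,\frac{\sin2\varepsilon b}{\cosh2\varepsilon w-\cos2\varepsilon b}.$$

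For $0<b<\omega$, the kernel $K_b$ has constant sign on $\mathbb R$ and integral $1-2b/\omega$. The resolvent kernel $G$ is defined by $(1+K_\pi*)^{-1}=1-G*$. The Fourier transforms are

$$\hat s=\frac1{2\cosh\frac{\pi k}2},\qquad\hat K_b=\frac{\sinh k(\frac\omega2-b)}{\sinh\frac{k\omega}2},\qquad\hat G=\frac{\sinh k(\frac\omega2-\pi)}{\sinh\frac{k\beta}2}\,\hat s .$$

In particular $s+K_\pi*s=K_{\pi/2}$, and $G$ is smooth and decays exponentially. We also put

$$k_v=\tfrac12(K_{\pi-v}+K_{\pi+v}),\qquad l_v(u)=\frac12\log\Big|\frac{\operatorname{sh}(w+i\pi)\operatorname{sh}(w-i\pi)}{\operatorname{sh}^2w}\Big|,\quad w=u+iv .$$

**(B.1)** If $\varepsilon\le\frac12$, then $G\ge0$, $\int G\le\frac12$ and $\int(k_v)_+\le1-\varepsilon$.

Indeed, $G$ is the convolution of $s$ with the kernel $K_{\pi/2}$ formed with period $\beta$ in place of $\omega$. The last bound follows from the integrals of $K_{\pi\pm v}$.

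**(B.2)** If $\varepsilon>\frac12$, then $G\le0$, $1-\int G=1/(2g)$ and $|G(u)|\lesssim e^{-|u|}$. For $|v|\le\beta$, we have $\int(k_v)_+\le\frac12(4g-1)_+\le g$.

The sign follows from the Neumann series, since $K_\pi\le0$. The decay holds because the only poles of $\hat G$ in $|\operatorname{Im}k|<2$ are the simple poles at $\pm i$.

**(B.3)** Let $\varepsilon>\frac12$ and $\beta<|v|\le\omega/2$. Put $c_1=|v|-\pi/2$ and $c_2=\beta-c_1$; both lie in $(-\pi/2,\pi/2)$. Then

$$d_v:=k_v-G*k_v=\operatorname{Re}\big[s(u+ic_1)+s(u+ic_2)\big],$$

$$l_v-l_0*d_v=-2\pi\int_{-c_1}^{c_2}\operatorname{Re}s(u+ic)\,dc .$$

For $|c|<\pi/2$, the function $\operatorname{Re}s(u+ic)$ is even and positive, with integral $\frac12$. At least a fixed fraction of this integral lies in $[0,1]$. In particular $d_v$ is an even probability density.

**(B.4)** For all $\varepsilon$ we have $l_0\ge0$, $\|l_v\|_1\lesssim1$, and

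$$\int l_v=\pi^2g-\pi\min(|v|,\beta_0).$$

The identities in (B.3) and (B.4) follow from the transforms above and from that of $\log|\operatorname{sh}(u+ib)|$. For $0\le b\le\omega$ and $k\ne0$, the latter is

$$-\frac{\pi\cosh k(\omega/2-b)}{k\sinh(k\omega/2)} .$$

## References

- [Av04] A. Avila, *Convergence of an exact quantization scheme*, Comm. Math. Phys. 249 (2004).
- [Bax82] R. Baxter, *Exactly Solved Models in Statistical Mechanics*, Academic Press, 1982.
- [BKKL21] V. Bazhanov, G. Kotousov, S. Koval, S. Lukyanov, *Scaling limit of the $\mathcal Z_2$ invariant inhomogeneous six-vertex model*, Nucl. Phys. B 965 (2021).
- [BLZ01] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, *Spectral determinants for Schrödinger equation and Q-operators of conformal field theory*, arXiv:hep-th/9812247.
- [BLZ03] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, *Higher-level eigenvalues of Q-operators and Schrödinger equation*, arXiv:hep-th/0307108.
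- [CM21] R. Conti, D. Masoero, *Counting monster potentials*, arXiv:2009.14638.
- [CM23] R. Conti, D. Masoero, *On solutions of the Bethe Ansatz for the quantum KdV model*, Comm. Math. Phys. 402 (2023).
- [DDT07] P. Dorey, C. Dunning, R. Tateo, *The ODE/IM correspondence*, J. Phys. A 40 (2007).
- [DdV97] C. Destri, H. de Vega, *Non-linear integral equation and excited-states scaling functions in the sine-Gordon model*, Nucl. Phys. B 504 (1997).
- [Deg24] G. Degano, *ODE/IM correspondence in the semiclassical limit: large degree asymptotics of the spectral determinants for the ground state potential*, arXiv:2409.07866.
- [DG86] J. Duistermaat, F. Grünbaum, *Differential equations in the spectral parameter*, Comm. Math. Phys. 103 (1986).
- [DKLM26] H. Duminil-Copin, K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268. (Their $\Delta$ has the opposite sign to ours.)
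- [DT99] P. Dorey, R. Tateo, *Anharmonic oscillators, the thermodynamic Bethe ansatz, and nonlinear integral equations*, arXiv:hep-th/9812211; *On the relation between Stokes multipliers and the T-Q systems of conformal field theory*, arXiv:hep-th/9906219.
- [FHV12] G. Felder, A. Hemery, A. Veselov, *Zeros of Wronskians of Hermite polynomials and Young diagrams*, Physica D 241 (2012).
- [FV24] G. Felder, A. Veselov, *Harmonic locus and Calogero–Moser spaces* (2024).
- [GJS18] E. Granet, J. Jacobsen, H. Saleur, *A distribution approach to finite-size corrections in Bethe Ansatz solvable models*, arXiv:1801.05676.
- [KBP91] A. Klümper, M. Batchelor, P. Pearce, *Central charges of the 6- and 19-vertex models with twisted boundary conditions*, J. Phys. A 24 (1991).
- [KL19] G. Kotousov, S. Lukyanov, *Bethe state norms for the Heisenberg spin chain in the scaling limit*, arXiv:1906.07081.
- [Koz18] K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, arXiv:1508.05741.
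- [MR26] D. Masoero, G. Ruzza, *ODE/IM correspondence at the free-fermion point. Laguerre Wronskians, shifted symmetric functions, and quantum KdV*, arXiv:2605.24563.
- [Obl99] A. Oblomkov, *Monodromy-free Schrödinger operators with quadratically increasing potentials*, Theoret. Math. Phys. 121 (1999).
- [TV95] V. Tarasov, A. Varchenko, *Bases of Bethe vectors and difference equations with regular singular points*, arXiv:q-alg/9504011.
- [Wil98] G. Wilson, *Collisions of Calogero–Moser particles and an adelic Grassmannian*, Invent. Math. 133 (1998).
- [YY66] C. N. Yang, C. P. Yang, *One-dimensional chain of anisotropic spin-spin interactions I, II*, Phys. Rev. 150 (1966).
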